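\documentclass{article}
\usepackage[hmarginratio=1:1]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kb}{\overline{k}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Sb}{\overline{S}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\hh}{\hat{h}}
\newcommand{\dist}{\mathrm{dist}}

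\title{Brauer Classes of Bounded Degree on Smooth Projective Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective variety over a number field. We prove that for every $d$ the geometric Brauer group of $X$ contains only finitely many classes with at most $d$ Galois conjugates, and we give an algorithm which lists them. In particular the transcendental Brauer group of $X$ has a computable bound, and the Brauer-Manin set of every surface with torsion free geometric Picard group is computable. One step is a proof of the Tate conjecture for divisors over number fields, the Galois counterpart of the de Rham-Betti conjecture in degree two. The main tool is a transcendence argument on torsors under an abelian fibration. It shows that a torsor with an approximate section at every complex place, and with controlled behaviour at the finite places, has bounded order.
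\end{abstract}
\tableofcontents

\section{Introduction}
Given a smooth projective variety $X$ over a number field $k$, one would like to recognise the divisor classes on $\Xb=X_{\kb}$ from arithmetic structures on cohomology. There are two classical predictions (see \cite[Chapter 7]{An}). The de Rham-Betti conjecture asserts that a class in $\HH^2(X(\C),\Q(1))$ whose de Rham coordinates are algebraic numbers comes from a divisor. The Tate conjecture asserts the analogue for Galois invariant $\ell$-adic classes.

For abelian varieties the first prediction is a theorem \cite{BC}, on which the computations of de Rham-Betti groups by Kreutz-Shen-Vial \cite{KSV} and by Ji \cite{Ji} rest. Ji points out that the case of an arbitrary variety was open. Since then OpenAI has announced a period orbit theorem \cite{OAI}. As reported in \cite[Section 8.1]{Is} (see also \cite{Xi}), it says that algebraic relations among periods are preserved by the connected $2$-adic monodromy group. This moves the problem to the Galois side, at one prime and with rational coefficients.

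In this article we treat the Galois side in degree two, for all primes together and with finite coefficients. The relevant object is the geometric Brauer group
$$\Br(\Xb)=\HH^2(\Xb,\Q/\Z(1))\big/\big(\NS(\Xb)\otimes\Q/\Z\big).$$

\begin{definition}
The \textit{degree} of a class in $\Br(\Xb)$ is the number of its conjugates under $G_k=\mathrm{Gal}(\kb/k)$.
\end{definition}

\begin{question}\label{q}
Fix $X$ and an integer $d\geq1$.
\begin{enumerate}
\item Are there only finitely many classes of degree at most $d$?
\item If so, can they be found from equations for $X$?
\end{enumerate}
\end{question}

For $d=1$ the first part is a question of Skorobogatov and Zarhin \cite{SZ}. The second part does not follow formally from the first, because one has to know at which prime to stop searching. We answer both.

\begin{theorem}[=Theorem \ref{algorithm}]\label{introA}
For every smooth projective geometrically connected variety $X$ over a number field and every $d$, the set of classes of degree at most $d$ in $\Br(\Xb)$ is finite. There is an algorithm which takes $X$ and $d$ as input and computes this set.
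\end{theorem}

The stopping criterion is the following.

\begin{theorem}[=Theorem \ref{largeprimes}]\label{introB}
One can compute from $X$ a constant $C$ such that a class in $\Br(\Xb)$ of prime order $\ell$ and degree $d$ satisfies $\log\ell\leq Cd$.
\end{theorem}

\begin{corollary}[=Corollary \ref{BM}]
The Brauer-Manin set of a smooth projective surface over a number field with torsion free geometric Picard group is computable.
\end{corollary}

This covers for example all smooth surfaces in $\PP^3$. The algorithm terminates at the remaining primes because of the next statement.

\begin{theorem}[=Theorem \ref{tate}]\label{introC}
For every prime $\ell$ the group $\Br(\Xb)^{G_k}[\ell^\infty]$ is finite. Thus the Tate conjecture for divisors holds for $X$.
\end{theorem}

The closest earlier results are the following. The Tate conjecture for divisors is known for abelian varieties \cite{Fa83} and for many varieties with $h^{2,0}=1$ \cite{Mo}. Finiteness of $\Br(\Xb)^{G_k}$ is known for abelian varieties and K3 surfaces \cite{SZ}, also uniformly over extensions of bounded degree \cite{OS}. Effective bounds are known for K3 surfaces of degree two \cite{HKT} and for Kummer surfaces \cite{CTTV}. All these proofs go through Faltings' isogeny theorem or an effective form of it. Poonen, Testa and van Luijk \cite{PTL} compute $\NS(\Xb)$ assuming the Tate conjecture, and Kresch and Tschinkel \cite{KT} compute Brauer-Manin sets of surfaces assuming an effective bound for the Brauer group.

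Let us say what is not claimed. We do not prove the de Rham-Betti conjecture unconditionally; Remark \ref{drb} only records that its degree two case follows from Theorem \ref{introC} and the period orbit theorem. We know the December 2026 preprints of OpenAI only through secondary accounts and use none of them in our proofs. They may well imply cases of Theorem \ref{introC}, for which we claim no priority. The contribution we stress is the effective control of all primes in Theorems \ref{introA} and \ref{introB}. We give no bound for the running time.

We now describe the method. As in the work of Artin and Swinnerton-Dyer \cite{ASD}, a pencil of curves turns a Brauer class into a torsor under an abelian fibration. By the box principle, a bounded multiple of a class of bounded degree is close to the origin in $\HH^2(X(\C),\R/\Z(1))$ for every complex embedding. Its torsor then has local sections which nearly glue. Although these torsors have no polarization of bounded degree, they have a $\Q$-polarization of bounded degree and bounded height, so we can construct an auxiliary section by the slope method \cite{Bo}. The approximate section depends on the complex embedding. To deal with this we use algebraic points of small height which are close to it at a small proportion of the embeddings. This idea is in the spirit of Philippon's algebraic approximations \cite{Ph}, and we obtain the points from Zhang's inequality \cite{Zh}. At the primes dividing the order of the class we use theorems of Faltings \cite{Fa89} and Qin \cite{Qin}.

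\medskip
\noindent\textbf{Notations and Conventions}
\begin{enumerate}
\item We put $\C_\infty=\C$. If $K$ is a number field and $f$ is a function of the embeddings $\tau:K\to\C_p$, $p\leq\infty$, we write
$\int f=\sum_{p\leq\infty}[K:\Q]^{-1}\sum_{\tau}f(\tau)$.
The parts with $p=\infty$ and $p<\infty$ are $\int_\infty f$ and $\int_{\mathrm{fin}}f$. These numbers do not change when $K$ is enlarged.
\item In Sections 2 to 4 the field $k$ contains $\sqrt{-1}$. Choices made at complex embeddings are made compatibly with complex conjugation.
\item On a scheme over $\PP^1$ we write $L(a)$ for $L\otimes\mathcal O_{\PP^1}(a\cdot\infty)$.
\end{enumerate}

\section{Preliminaries}
\subsection{Abelian Schemes and Their Torsors}

\begin{setup}\label{setup}
Let $U=\mathrm{Spec}\,k[u,1/\Delta]\subset\PP^1$, where no conjugate of the polynomial $\Delta$ has a zero on the unit circle. Let $A\to U$ be an abelian scheme of relative dimension $g\geq1$ with $\mathrm{End}(A_{\kb(u)})=\Z$. We fix the following data.
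\begin{enumerate}
\item A smooth group scheme $A^\circ\to\PP^1$ with connected fibres extending $A$, and a symmetric line bundle $L$ on $A^\circ$, rigidified along the zero section.
\item Sections $y_0,\dots,y_n$ of some $L(a)$, $a\geq0$, which embed $A$ in $\PP^n_U$, such that $y_0,\dots,y_g$ have no common zero on the generic fibre. We put $\delta=(L^g)$ on that fibre.
\item Equations $z=(z_1,\dots,z_g)$ for the zero section of $A$ in a Zariski neighbourhood of it. We write $[z]$ for the point near zero with coordinates $z$.
\end{enumerate}
Every nonzero abelian variety over $k(u)$ with endomorphism ring $\Z$ over $\kb(u)$ can be put in this form. One takes the identity component of the N\'eron model, shrinks $U$ and translates $u$ by a large integer.

For each $\sigma:k\to\C$ we also fix a finite cover of $\PP^1(\C)$ by discs $D_j'$, and larger concentric discs $D_j$. Each $D_j$ contains at most one point outside $U_\sigma$, and $\overline D_i\cap\overline D_j\subset U_\sigma$ for $i\neq j$. We fix a trivialization of $\mathrm{Lie}\,A^\circ$ near $\overline D_j$, with coordinates $w$, and a frame $\eta_j$ of $\exp^*L(a+2)$ near $\overline D_j\times\{|w|\leq1\}$. Taking the discs small and rescaling $w$, we may assume that $\eta_j$ comes from an algebraic frame.
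\end{setup}

We have $[N]^*L\cong L^{N^2}$ on all of $A^\circ$. Indeed this holds generically, the fibres are irreducible, and both sides are rigidified. Over $U$ we give $L$ its canonical metrics, for which the isomorphisms given by the theorem of the cube are isometries, and we give $\mathcal O(\infty)$ the trivial metric. For $y\in A(\kb)$ and $0\neq\xi\in L_y$ we have $\int\log\|\xi\|=-\hh(y)$, where $\hh\geq0$ is the N\'eron-Tate height.

Let $T\to U_{\kb}$ be a torsor under $A[N]$. We denote by $A_T$ the induced torsor under $A$, and by $[A_T]\in\HH^1(\kb(u),A)$ its class. There is a finite \'etale map
$$\pi:A_T\to A,\qquad \pi(t+x)=Nx\quad(t\in T,\ x\in A).$$
For $x\in A_T(\kb)$ we put $\hh(x)=\hh(\pi x)/N^2$. This equals $\hh(x-t)$ for any $t\in T$ in the fibre of $x$.

\begin{definition}
The torsor $T$ is \textit{$\varepsilon$-small} at $\tau:\kb\to\C$ if $T_\tau$ has holomorphic sections $t_j$ over the sets $D_j\cap U$ such that $t_i-t_j=\exp c_{ij}$ on $D_i\cap D_j$, with $c_{ij}$ holomorphic and $|c_{ij}|\leq\varepsilon$ in both trivializations.
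\end{definition}

\subsection{Local Charts and Leading Coefficients}
Put $\lambda_\tau(u)=\log\max(1,|u|_\tau,|\Delta(u)|_\tau^{-1})$. We call \textit{moderate} a function $\kappa(\tau,u)=c_\tau+c\lambda_\tau(u)$ with $c,c_\tau\geq0$ and $c_\tau=0$ for almost all $\tau$. Then $\int\kappa(\cdot,u)$ is bounded by a linear function of the height of $u$. In particular it is bounded on roots of unity.

\begin{lemma}\label{charts}
There is a moderate function $\kappa$ with the following property. Let $\tau$ be a finite embedding and $u_0\in U(\C_p)$. Write $\kappa=\kappa(\tau,u_0)$ and $D=\{|u-u_0|<e^{-\kappa}\}$. Then $\lambda_\tau$ is constant on $D$, we have $\log\|y_i\|\leq\kappa$ over $D$, and:
\begin{enumerate}
\item The coordinates $(u,z)$ identify $D\times\{|z|<e^{-\kappa}\}$ with an open subgroup $A^+$ of $A_D$, on which multiplication by integers prime to $p$ is invertible.
\item Through each $y\in A_{u_0}(\C_p)$ there is an analytic section $Y_y$ over $D$, with $Y_0=0$. On $Y_y+A^+$ the bundle $L$ has a frame $e$ with $|\log\|e\||\leq\kappa$.
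\item Over $\{|u-u_0|<e^{-2\kappa}\}$ the section $Y_y+Y_{y'}-Y_{y+y'}$ takes values in $A^+$.
\end{enumerate}
For complex $\tau$ and $|u_0|=1$ the bound on $\|y_i\|$, the chart $A^+$ (which is no longer a subgroup) and assertion (2) are still available.
\end{lemma}

\begin{proof}
A fixed element of $\mathcal O(U)$ is bounded by the exponential of a moderate function. Suppose finitely many forms with coefficients in $\mathcal O(U)$ have no common zero on $A$, or on $A\times_UA$. By the Nullstellensatz there is then a moderate $\kappa_0$ such that, at every point with normalized homogeneous coordinates, one of the forms has absolute value at least $e^{-\kappa_0}$.

Apply this to a complete system of duplication formulas. Tate's telescoping series then shows that the logarithm of the ratio of the canonical metric to the Weil metric is bounded by a moderate function. Next apply it to addition and inversion formulas, to the Jacobian minors expressing smoothness of $A\to U$, and to the Jacobian of $z$ along the zero section. By Hensel's lemma there are sections $Y_y$ and a chart $z$. These, and the group operations, are given by power series whose coefficients of degree $j\geq1$ are bounded by $e^{j\kappa_1}$ for a moderate $\kappa_1$. The same $y_i$ is maximal at all points at distance less than $1$ from $y$, and provides the frame. All assertions follow when $\kappa$ is a large multiple of the sum of these moderate functions. The complex case follows from compactness.
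\end{proof}

\begin{definition}
Let $\tau:\kb\to\C_p$ be finite, $u_0\in U(k)$ and $0<r\leq e^{-\kappa}$. We say that $T$ is \textit{$r$-split} at $(\tau,u_0)$ if $A_T$ has an analytic section $\mathfrak s$ over $\{|u-u_0|<r\}$ such that $\pi\circ\mathfrak s$ takes values in $A^+$.
\end{definition}

Let $F$ be a section of $\pi^*L^{m/N^2}$, where $N^2\mid m$, and let $x\in A_T(\kb)$ lie over $u_0$. Choose a formal section $\mathfrak s_x$ through $x$ and a formal frame $e$, and expand
$$F(\mathfrak s_x(u)+[z])=\sum F_{i,\mu}\,(u-u_0)^iz^\mu\,e .$$
Order the monomials by total degree, then by increasing $i$, then arbitrarily. Changing $\mathfrak s_x$ transforms the lowest homogeneous part by a substitution $z\mapsto z+c(u-u_0)$. Hence the first monomial which occurs is independent of the choices. So is its \textit{leading coefficient} $\xi=F_{i,\mu}e(x)$. This lies in the fibre of $\pi^*L^{m/N^2}$ at $x$, and
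\begin{equation}\label{product}
\int\log\|\xi\|=-m\hh(x).
\end{equation}
We may therefore estimate $\xi$ with a different section $\mathfrak s_x$ at each embedding.

\begin{lemma}\label{cauchy}
Suppose that $T$ is $r$-split at $(\tau,u_0)$, or that $\tau$ is complex, $|u_0|=1$ and $r=e^{-\kappa}$. Then
$$\log\|\xi\|_\tau\leq\log\sup_{A_{T,D}}\|F\|_\tau+(i+|\mu|)\log(1/r)+4m\kappa .$$
The leading coefficient of the restriction of $F$ to the fibre over $u_0$ satisfies this with $r=e^{-\kappa}$, without any splitting hypothesis.
\end{lemma}

\begin{proof}
In the complex case, and on a single fibre, take for $\mathfrak s$ a section of $T$. Put $P=\pi\circ\mathfrak s$, $y=x-\mathfrak s(u_0)$, $\mathfrak s_x=\mathfrak s+Y_y$ and $Z=Y_y+[z]$. Then $\pi(\mathfrak s_x+[z])=P+NZ$. The theorem of the cube gives an isometry
$$(P+NZ)^*L\cong(P+Z)^*L^{N}\otimes P^*L^{1-N}\otimes Z^*L^{N^2-N}.$$
By Lemma \ref{charts}(2) the right hand side has a frame with $|\log\|\cdot\||\leq2N^2\kappa$. Take its $(m/N^2)$-th power and apply Cauchy's inequality on the polydisc of radius $r$.
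\end{proof}

\subsection{Algebraic Points Close to Prescribed Complex Points}

\begin{lemma}\label{zhang}
Let $B$ be an abelian variety of dimension $n$ over a totally imaginary number field $K$, with a symmetric ample line bundle $L$. Give each $B_\tau(\C)$ the flat metric defined by $L$, and assume that the injectivity radii are at least $r_0$, where $0<r_0\leq1$. There is $\alpha_0=\alpha_0(n,r_0)\in(0,1]$ such that the following holds for $0<\alpha\leq\alpha_0$. Given points $\nu_\tau\in B_\tau(\C)$ and numbers $t_\tau\geq0$, there is $y\in B(\overline K)$ with
$$\hh(y)+\frac{\alpha^{n+1}}{(n+1)(L^n)}\int_\infty t\ \leq\ \alpha\int_\infty\gamma+1,\qquad
\gamma_\tau=\min\Big(t_\tau,\log^+\frac1{\dist(\tau y,\nu_\tau)}\Big).$$
\end{lemma}

\begin{proof}
Let $\omega$ be the curvature form of $L$, and normalize $dd^c$ so that $(dd^c\log|w|)^n$ is the Dirac mass. Put $\varrho=\dist(\cdot,\nu_\tau)/r_0$ and $\varphi_0=\chi(\varrho)\log\varrho$. Here $0\leq\chi\leq1$ is a smooth cutoff, equal to $1$ on $[0,1/2]$ and to $0$ beyond $3/4$. Choose $\alpha_0$ with $\omega+\alpha_0dd^c\varphi_0\geq0$.

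The function $\varphi_\tau=\alpha\max(\varphi_0,-t_\tau)$ is continuous and $\omega$-plurisubharmonic, and $-\alpha\gamma_\tau\leq\varphi_\tau\leq0$. If $t_\tau>1$, then $(\omega+dd^c\varphi_\tau)^n$ has mass at least $\alpha^n$ on the ball where $\varphi_\tau=-\alpha t_\tau$. Multiply the canonical metric of $L$ at each complex $\tau$ by $e^{-\varphi_\tau}$. The result $\overline L$ is semipositive. As the canonical metrics have self-intersection zero,
$$\overline L^{\,n+1}=\int_\infty\sum_{j=0}^n\int_{B_\tau(\C)}\varphi_\tau(\omega+dd^c\varphi_\tau)^j\omega^{n-j}\leq-\alpha^{n+1}\int_\infty(t-1).$$
By \cite[Theorem 1.10]{Zh} the infimum on $B(\overline K)$ of the height $\hh(y)+\int_\infty\varphi_\tau(\tau y)$ of $\overline L$ is at most $\overline L^{\,n+1}/((n+1)(L^n))$. Take $y$ whose height is within $1/2$ of the infimum.
\end{proof}

\section{Small Torsors Have Bounded Order}
We work in Setup \ref{setup}. This section is devoted to the following theorem. The essential point is that nothing in it depends on $N$.

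\begin{theorem}\label{core}
There are points $u_1,\dots,u_s\in U(k)$ and an integer $M\geq1$, and for each $R\geq0$ a number $\varepsilon>0$, with the following property. Let $T$ be a torsor under some $A[N]$ over $U_{\kb}$ such that
\begin{enumerate}
\item $T$ is $\varepsilon$-small at every $\tau:\kb\to\C$;
\item for each $i$ and each finite $\tau$, the torsor $T$ is $r_i(\tau)$-split at $(\tau,u_i)$, where $r_i(\tau)$ depends only on $\tau|_k$ and $\int_{\mathrm{fin}}\log(1/r_i)\leq R$.
\end{enumerate}
Then $M[A_T]=0$. The points $u_i$ and the numbers $M$ and $\varepsilon$ are computable.
\end{theorem}

\subsection{Propagation along an Approximate Section}
Let $A_T^\circ$ be the normalization of $A^\circ$ in $A_T$. Suppose $T$ is $\varepsilon$-small at $\tau$, and let $F$ be a section of $\pi^*L^{m/N^2}((a+2)m)$ on $A_T^\circ$. The map $x\mapsto t_j+x$ lifts $[N]$ through the finite map $\pi$. So it extends to a holomorphic map $A^\circ|_{D_j}\to A^\circ_T$. We obtain holomorphic functions
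$$f_j(u,w)=F(t_j+\exp w)/\eta_j^m\qquad(u\in D_j,\ |w|\leq1).$$
Put $\|F\|_*=\max_j\sup|f_j|$.

\begin{lemma}\label{tube}
There is a constant $C_0\geq1$, depending only on Setup \ref{setup}, with the following property. Let $u_1,\dots,u_s$ be distinct points of the unit circle, let $0<\theta\leq1$ with $s\theta\geq2C_0$, and let $\varepsilon\leq\rho<1$. Suppose that for each $i$ the section $F$ has multiplicity at least $\theta m$ at a point $x_i$ over $u_i$, and that $\dist(x_i,t_j(u_i))\leq\rho$ for some $j$ with $u_i\in D_j'$. Then for all $j$
$$|f_j(u,w)|\leq e^{Cm}\|F\|_*\max(|w|,\rho)^{\theta m/2}\qquad(u\in D_j',\ |w|\leq1),$$
where $C$ depends only on the setup and on the points $u_i$.
\end{lemma}

\begin{proof}
We may assume $\|F\|_*=1$. Consider the continuous subharmonic functions
$$\psi_j(u)=\max\Big(0,\ \sup_{|w|\leq1}\Big[\frac1m\log|f_j(u,w)|-\theta\log\max(|w|,\rho)\Big]\Big).$$
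On $D_i\cap D_j$ we have $t_i+\exp w=t_j+\exp w'$ with $|w'|\leq C_1\max(|w|,\rho)$, for a constant $C_1\geq1$. If $C_1\max(|w|,\rho)\leq1$, then $|f_i(u,w)|\leq e^{C_2m}|f_j(u,w')|$, because $\eta_i$ and $\eta_j$ have norms bounded above and below there. Otherwise the bracket defining $\psi_i$ is at most $\log C_1$. Hence $|\psi_i-\psi_j|\leq C_3:=C_2+\log C_1$ on overlaps.

Choose smooth functions $\chi_j\leq0$ on $\PP^1(\C)$, equal to $0$ on $D'_j$ and to $-C_3-1$ near $\partial D_j$. Put
$$\psi(u)=\max_{j:\,u\in D_j}\big(\psi_j(u)+\chi_j(u)\big).$$
The $j$-th term does not attain the maximum near $\partial D_j$. So $\psi$ is continuous, and $\mu=dd^c\psi+C_0\omega_{\mathrm{FS}}$ is a positive measure of mass $C_0$ for a constant $C_0$ depending only on the $\chi_j$. With $\mathrm d\leq1$ the chordal distance, we have
$$\psi(u)=c+\int\log\mathrm d(u,v)\,d\mu(v)\leq c$$
for some constant $c$.

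The assertion is trivial if $\rho$ is bounded below, so let $\rho$ be small. Write $x_i=t_j+\exp w_i$ with $|w_i|\leq C\rho$. The Schwarz lemma gives $|f_j|\leq(C\max(|u-u_i|,|w-w_i|))^{\theta m}$. Therefore $\psi\leq C$ on each circle $|u-u_i|=\rho$. The mean of $\log\mathrm d(u,v)$ over the $i$-th circle is at least $\log\max(\rho,\mathrm d(u_i,v))-C$, and a given $v$ is close to at most one $u_i$. Averaging over all $s$ circles, we obtain
$$c\leq\frac{C_0}s\log\frac1\rho+C\leq\frac\theta2\log\frac1\rho+C .$$
Since $\psi_j\leq\psi\leq c$ on $D_j'$, the lemma holds for $|w|\leq\rho$. It holds for $|w|=1$ by our normalization, and in between by Hadamard's three circles theorem.
\end{proof}

\subsection{Divisors with a Point of High Multiplicity}

\begin{lemma}\label{zero}
Let $\Omega=\kb(u)$, and let $F$ be a nonzero section of $\pi^*L^{m/N^2}$ on $A_{T,\Omega}$. Suppose $F$ has multiplicity at least $\theta m/4$ at some geometric point. Then the order of $[A_T]$ is at most $l^g\delta$, where $l=\lfloor4g/\theta\rfloor+g+1$.
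\end{lemma}

\begin{proof}
For $x\in A_T(\overline\Omega)$ let $L_x$ be the pullback of $L$ by $y\mapsto y-x$. For $t\in T(\overline\Omega)$, the section $F$ is a section of $L_t^m$. Let $\mathcal J$ be the multiplier ideal of $\frac{4g}{\theta m}\mathrm{div}F$. It is nonzero and Galois stable. It is not the unit ideal, because this $\Q$-divisor has a point of multiplicity at least $g$. By Nadel vanishing and Castelnuovo-Mumford regularity, $\mathcal J\otimes L_t^l$ is globally generated (see \cite[Sections 9.3 and 9.4]{La}). Let $Y$ be the union of the components of largest dimension $e<g$ of the zero locus of $\mathcal J$. It is defined over $\Omega$, and B\'ezout's theorem gives $\deg Y\leq l^g\delta$.

For $x\in A_T(\overline\Omega)$ write the zero-cycle $Y\cdot L_x^e$ as $\sum n_y(y)$, and put $q(x)=\sum n_y(y-x)\in A(\overline\Omega)$. This depends only on the rational equivalence class of the cycle, so $q$ is Galois equivariant. Replacing one factor $L_x$ by $L_{x+b}$ changes the sum of the cycle by $\phi(b)$. Here $\phi$ is Matsusaka's endomorphism attached to the classes of $Y\cdot L_x^{e-1}$ and $L_x$ modulo algebraic equivalence, and its rational trace is $2\deg Y$ (see \cite[Section 5.4]{BL}). It is defined over $\Omega$, so it is the integer $\deg Y/g$. Consequently
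$$q(x+b)=q(x)-n'b,\qquad n'=(1-e/g)\deg Y\in\Z_{>0}.$$
This also holds for $e=0$. Thus $n'(\varsigma x-x)=q(x)-\varsigma q(x)$ for $\varsigma\in\mathrm{Gal}(\overline\Omega/\Omega)$, which says that $n'[A_T]=0$.
\end{proof}

\subsection{Proof of Theorem \ref{core}}
\textbf{Step (1): Choice of parameters.} Since $g\geq1$, we can choose $\theta\leq1$ so small that $s=\lceil2C_0/\theta\rceil$ satisfies $s\theta^{g+1}\leq1/2$. Choose distinct $u_1,\dots,u_s\in\Q(\sqrt{-1})$ of absolute value $1$, and put $M=(l^g\delta)!$ with $l$ as in Lemma \ref{zero}.

Choose $\alpha'\leq\theta/4$ which is admissible in Lemma \ref{zhang} for all fibres of $A$ over the unit circle, and put $c'=\alpha'^{\,g+1}/((g+1)\delta)$. Then choose $\alpha\leq c'/2$ which is admissible for $B=\prod A_{u_i}$. Let $c>0$ be the corresponding coefficient of $\int_\infty t$.

Let $T$ satisfy the hypotheses with some $\varepsilon<1$. Below, $C$ denotes constants which depend only on the setup, the choices just made and $R$.

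\medskip\noindent\textbf{Step (2): Algebraic points near the approximate section.} Identify $A_{T,u_i}$ with $A_{u_i}$ by a point of $T$, over a suitable number field. Apply Lemma \ref{zhang} to $B$ with $t_\tau=\log(1/\varepsilon)$. For the $i$-th component of $\nu_\tau$ take $t_j(u_i)$, where $\tau(u_i)\in D_j'$. We get points $x_i\in A_{T,u_i}(\kb)$ and numbers $\gamma_\tau$. With $G=\int_\infty\gamma$ they satisfy
\begin{equation}\label{first}
\sum_i\hh(x_i)+c\log(1/\varepsilon)\leq\alpha G+1 .
\end{equation}
It suffices to prove that $G\leq C$ unless $M[A_T]=0$, because (\ref{first}) rules out $G\leq C$ when $\varepsilon$ is small. Let $K$ be a number field over which $T$ and the $x_i$ are defined.

\medskip\noindent\textbf{Step (3): The auxiliary section.} The field $K(A_T)$ has degree $\delta N^{2g}$ over $K(u,y_1/y_0,\dots,y_g/y_0)$, where we omit $\pi^*$ from the notation. It has a basis of the form $e_j/y_0^{n_0}$, with the $e_j$ sections of $\pi^*L^{n_0}(a_0)$ on $A_T^\circ$ for some $n_0$ and $a_0$. Let $m$ be a large multiple of $N^2$. The products
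$$e_j\,u^i\,y_0^{\mu_0}\cdots y_g^{\mu_g},\qquad 0\leq i\leq m,\quad|\mu|=m/N^2-n_0,$$
are linearly independent sections of $\pi^*L^{m/N^2}((a+2)m)$. Their number $n_m$ is asymptotic to $\delta m^{g+1}/g!$. Let $E$ be their span over $K$. For $F\in E$ let $|F|_\tau$ be the norm of the coefficient vector, which is the maximum norm at finite $\tau$ and the Hermitian norm at complex $\tau$.

The functions $\log\|e_j\|$ are bounded above by a moderate function $\kappa'$ which depends on $T$ but not on $m$. So over the disc $D$ of Lemma \ref{charts} around $u_0$ we have $\log\|F\|_\tau\leq\log|F|_\tau+m(\lambda_\tau+\kappa)+\kappa'$ for finite $\tau$. There is a similar bound for complex $\tau$. Hence, when $u_0$ is one of the $u_i$ or a root of unity, and $m$ is large in terms of $T$,
\begin{equation}\label{size}
\log\sup_{A_{T,D}}\|F\|_\tau\leq\log|F|_\tau+b_\tau,\qquad b_\tau\geq0,\quad\int b\leq Cm .
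\end{equation}
The same estimate over the circles $\partial D_j$, which lie in $U$, and the maximum principle in $u$ give
\begin{equation}\label{star}
\|F\|_*\leq e^{Cm}|F|_\tau\qquad(\tau\text{ complex}).
\end{equation}

We impose multiplicity at least $\theta m$ at each $x_i$, by killing the Taylor coefficients one at a time in the order fixed in Section 2.2. There are asymptotically $s(\theta m)^{g+1}/(g+1)!$ conditions, hence at most $n_m/2$ for large $m$. Each is a linear map from the current subspace to a line of normalized Arakelov degree $m\hh(x_i)$. By Lemma \ref{cauchy}, hypothesis (2) and (\ref{size}), its operator norms satisfy $\int\log\|\cdot\|\leq Cm$. So passing to its kernel lowers the degree by at most $m(\hh(x_i)+C)$, which is at most $m(\alpha G+C)$ by (\ref{first}).

The final subspace thus has dimension at least $n_m/2$ and slope at least $-m(\alpha G+C)$. Minkowski's theorem \cite{BV} loses only a term $O_K(\log n_m)$. For large $m$ we obtain a nonzero $F\in E$, with multiplicity at least $\theta m$ at every $x_i$, such that
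\begin{equation}\label{height}
\int\log|F|\leq m(\alpha G+C).
\end{equation}
We now fix $m$ and $F$. Lemma \ref{tube} with $\rho=e^{-\gamma_\tau}$, together with (\ref{star}), gives at every complex $\tau$
\begin{equation}\label{small}
|f_j(u,w)|\leq e^{Cm}|F|_\tau\max(|w|,e^{-\gamma_\tau})^{\theta m/2}\qquad(u\in D_j',\ |w|\leq1).
\end{equation}
If $\gamma_\tau=0$ this is just (\ref{star}).

\medskip\noindent\textbf{Step (4): Extrapolation to other fibres.} Suppose $M[A_T]\neq0$. By Lemma \ref{zero}, $F$ has multiplicity less than $\theta m/4$ at all points of the generic fibre. As $A_T\to U$ is proper, the restriction of $F$ to all but finitely many fibres has the same property. Fix such a fibre over a root of unity $\zeta$.

Apply Lemma \ref{zhang} to $A_{T,\zeta}\cong A_\zeta$ with parameter $\alpha'$. Take $t_\tau=\gamma_\tau$ and $\nu_\tau=t_j(\zeta)$, where $\tau(\zeta)\in D_j'$. We get a point $y$ and numbers $\gamma'_\tau\leq\gamma_\tau$. With $G'=\int_\infty\gamma'$ they satisfy
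\begin{equation}\label{second}
\hh(y)+c'G\leq\alpha'G'+1 .
\end{equation}
Let $\xi$ be the leading coefficient at $y$ of the restriction of $F$ to this fibre. It has order less than $\theta m/4$. At finite $\tau$ we bound $\xi$ by Lemma \ref{cauchy} and (\ref{size}). At complex $\tau$ we use (\ref{small}) and Cauchy's inequality on a ball of radius $e^{-\gamma'_\tau}$ around $y$, which gives
$$\log\|\xi\|_\tau\leq\log|F|_\tau-\tfrac14\theta m\gamma'_\tau+Cm .$$
(If the ball does not fit in the chart, then $\gamma'_\tau\leq C$ and Lemma \ref{cauchy} gives the same bound.) Summing, and using (\ref{product}) and (\ref{height}), we find
$$\tfrac14\theta G'\leq\hh(y)+\alpha G+C .$$
We add this to (\ref{second}). Since $\alpha'\leq\theta/4$ and $\alpha\leq c'/2$, the result is $c'G/2\leq C$, as required.

\medskip\noindent\textbf{Step (5): Computability.} The algebraic data in Setup \ref{setup} are finite and their defining properties are decidable, so they can be found by enumeration. The same holds for the Nullstellensatz identities in Lemma \ref{charts}, and these determine $\kappa$ at the finite embeddings.

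All other constants are explicit expressions in finitely many bounds on fixed compact sets. These are bounds for algebraic functions and their derivatives, for the exponential map and the periods of $A$, for the canonical metric, and for the cutoff functions. The exponential map solves an algebraic differential equation, the periods are integrals of algebraic forms, and Tate's series converges at a known geometric rate. So rational bounds for all of them can be computed. The data $K$, $e_j$, $m$ and $\zeta$, which depend on $T$, do not enter the constants. This proves Theorem \ref{core}.\qed

\section{Torsors Attached to Brauer Classes of Surfaces}

\begin{setup}\label{surface}
Let $S$ be a smooth projective geometrically connected surface over $k$. After enlarging $k$, choose a Lefschetz pencil $(C_u)$ of high degree with geometrically integral members and a rational base point. Let $f:S'\to\PP^1$ be the associated fibration, which has a section. Let $J$ be its Jacobian and put $A=J/\Pic^0(S)\neq0$. The homology of $A$ is the vanishing cohomology, which is absolutely irreducible under monodromy \cite[5.5]{De}. Thus $\mathrm{End}(A_{\kb(u)})=\Z$, and we put $A$ in the form of Setup \ref{setup}, with $f$ smooth over $U$. Let $u_1,\dots,u_s$ and $M$ be given by Theorem \ref{core}.

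Let $\mathsf P\subset\HH^2(\Sb,\Q/\Z(1))$ be the group of classes of degree zero on the curves $C_u$. Represent $\beta\in\mathsf P$ by a class in $\HH^2(\Sb,\mu_N)$. The Leray spectral sequence of $f$ gives an element of $\HH^1(U_{\kb},J[N])$, and hence a torsor $T_\beta$ under $A[N]$. The class $[A_{T_\beta}]$ is the image of the Brauer class of $\beta$ under
$$\Br(\Sb)\hookrightarrow\Br(S'_{\kb(u)})\cong\HH^1(\kb(u),J)\to\HH^1(\kb(u),A).$$
Splitness is preserved when $N$ or $\beta$ is replaced by a multiple, because $A^+$ is a group. We call $\beta$ \textit{$R$-admissible} if $T_\beta$ satisfies condition (2) of Theorem \ref{core} for all sufficiently divisible $N$.
\end{setup}

\subsection{The Archimedean Places}

\begin{proposition}\label{box}
There is a computable integer $M_1\geq1$, and for each $R$ a computable integer $Q$, with the following property. If $\beta\in\mathsf P$ is $R$-admissible and has at most $d$ conjugates, then its image in $\Br(\Sb)$ is killed by $qM_1$ for some $1\leq q\leq Q^d$.
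\end{proposition}

\begin{proof}
Fix $\sigma:k\to\C$. The space $f^{-1}(D_j)$ retracts onto an irreducible curve. So a cohomology class of degree zero on the fibres, with coefficients in $\Z(1)$ or $\mu_N$, vanishes on it. This has two consequences.

First, the torsor under $J[N]$ defined by $\beta$ is trivial on each $D_j\cap U$. Its image under $J\to\mathrm{Alb}(S)$ is a torsor under a constant finite group. It therefore extends to $\PP^1$ and is trivial. The map $J\to A\times\mathrm{Alb}(S)$ is an isogeny, say of degree $M_0$. Hence $M[A_{T_\beta}]=0$ implies that $M_1=MM_0$ kills the Brauer class of $\beta$.

Second, let $\lambda^1,\dots,\lambda^b$ be a basis, modulo torsion, of the classes of degree zero in $\HH^2(S_\sigma(\C),\Z(1))$. Each $\lambda^h$ defines a torsor under the period lattice of $A$ which is trivial on the sets $D_j\cap U$. It is given by a \v Cech cocycle $\lambda^h_{ij}$ of periods, which can be computed from a triangulation. Suppose that $\tau$ extends $\sigma$ and that $\tau\beta=\sum b_h\lambda^h$ with $b_h\in\Q$. For $N$ sufficiently divisible, $T_\beta$ is then given at $\tau$ by the cocycle $\exp\sum_hb_h\lambda^h_{ij}$. So it is $(C\max|b_h|)$-small at $\tau$, for a computable $C$.

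Now $\tau\beta$ lies in the compact Lie group $\mathsf P_\sigma$ of degree zero classes in $\HH^2(S_\sigma(\C),\R/\Z(1))$. Its identity component is the torus spanned by the $\lambda^h$. Let $\varepsilon$ correspond to $R$. We can cover each $\mathsf P_\sigma$ by at most $Q_0$ sets, with $Q_0$ computable, such that the difference of two torsion points in one set gives an $\varepsilon$-small torsor.

The class $\tau\beta$ depends only on the restriction of $\tau$ to the field of definition of $\beta$. That field has at most $d[k:\Q]$ complex embeddings. Put $Q=Q_0^{[k:\Q]}$. Two of the classes $0,\beta,\dots,Q^d\beta$ lie in a common set at every embedding. Their difference $q\beta$ satisfies both hypotheses of Theorem \ref{core}.
\end{proof}

\subsection{The Finite Places}

\begin{lemma}\label{tame}
If $p\nmid N$, every torsor under $A[N]$ is $e^{-2\kappa}$-split at $(\tau,u_i)$ for all $\tau:\kb\to\C_p$.
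\end{lemma}

\begin{proof}
Work over the disc of radius $e^{-2\kappa}$. For $y\in A_{u_i}[N]$ the section $NY_y$ lies in $A^+$ by Lemma \ref{charts}(3). It is divisible by $N$ in $A^+$, so a torsion section passes through $y$. Thus $A[N]$ is constant over the disc. An abelian \'etale cover of degree prime to $p$ of a disc over $\C_p$ is trivial. So $T$ has a section $\mathfrak s$, and $\pi\circ\mathfrak s=0$.
\end{proof}

For large primes we use the following results of Faltings \cite[Theorems 2.6*, 6.2 and 7.1]{Fa89}. Consider a smooth scheme over the ring of integers of an unramified extension of $\Q_\ell$. Fontaine-Laffaille modules on it with filtration of length at most $\ell-2$ embed exactly and fully faithfully into local systems on the generic fibre. The image, consisting of the \textit{crystalline} local systems, is stable under subobjects and quotients. It contains the higher direct images, with or without compact supports, of $\Z/\ell$ on the complement of a smooth relative divisor in a smooth projective family, provided $\ell$ is large in terms of the relative dimension. Finally, the modules with weights in $[0,1]$ correspond to finite flat group schemes.

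\begin{lemma}\label{flat}
There is a computable $\ell_0$ with the following property. Let $\ell>\max(\ell_0,e^d+1)$ be prime, and let $\beta\in\HH^2(\Sb,\mu_\ell)$ have degree zero on $C_u$ and at most $d$ conjugates. Then $T_\beta$ is $1$-split at $(\tau,u_i)$ for all $i$ and all $\tau:\kb\to\C_\ell$.
\end{lemma}

\begin{proof}
Choose $\ell_0$ so that the above results apply to families of surfaces, and so that for $\ell>\ell_0$:
\begin{itemize}
\item $\ell$ is unramified in $k$ and prime to the torsion in $\HH^*(S(\C),\Z)$;
\item $S$, the family $(C_u)_{u\in U}$ and the data of Setup \ref{setup} have good reduction above $\ell$;
\item $\kappa(\tau,u_i)=\lambda_\tau(u_i)=0$ for $\tau$ above $\ell$.
\end{itemize}
The local system $\mathbb E$ on $U$ with stalks $\HH^2(\Sb,C_u;\mu_\ell)$ is then crystalline. It sits in an exact sequence
$$0\to A[\ell]\to\mathbb E\to\ker\big(\HH^2(\Sb,\mu_\ell)\to\HH^2(C_u,\mu_\ell)\big)\to0,$$
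and the fibre over $\beta$ is $T_\beta$ up to sign. Let $W$ be the span of the conjugates of $\beta$, and let $\mathbb E_W$ be its preimage. Both are crystalline.

By \cite[Th\'eor\`eme 5.3]{FL} the tame inertia characters of $W$ have the form $\psi^{\sum_{i<h}w_i\ell^i}$. Here $\psi$ is fundamental of level $h$, and the $w_i\in\{-1,0,1\}$ are, up to sign, the weights of $W$. An element of inertia permutes the conjugates of $\beta$, so its order $o$ on $W$ is at most $e^d<\ell-1$. Therefore $o\sum w_i\ell^i$ has absolute value less than $\ell^h-1$. For a lift of a generator of tame inertia it is also divisible by $\ell^h-1$. So all $w_i$ are zero.

It follows that $\mathbb E_W$ has the same weights as $A[\ell]$. Hence it extends to a finite flat group scheme, which is an extension of an \'etale group scheme by the $\ell$-torsion of the abelian scheme $A$. Let $\mathcal O$ be the completed maximal unramified extension of $\Z_\ell$. Over $\mathcal O[[u-u_i]]$ the torsor $T_\beta$ extends to a flat torsor. So $A_{T_\beta}$ extends to a smooth torsor, which has a section $\mathfrak s$. We subtract from $\mathfrak s$ a section of $A$ whose $\ell$-th multiple has the same reduction as $\pi\circ\mathfrak s$ at the closed point. Then $\pi\circ\mathfrak s$ lies in the formal group, which is $A^+$.
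\end{proof}

For a fixed prime we must allow bad reduction, but we need no effectivity.

\begin{lemma}\label{wild}
Suppose $S$ has a projective flat model $\mathcal S$ over $\mathcal O_k$, and fix a prime $\ell$. There is $r>0$ such that $T_\beta$ is $r$-split at $(\tau,u_i)$ for all $i$, all $\tau$ above $\ell$, all $N$ and all $\beta$ of degree zero in the image of $\HH^2_{\mathrm{fppf}}(\mathcal S,\mu_N)$.
\end{lemma}

\begin{proof}
Fix $i$ and a place $v\mid\ell$. The pencil defines a morphism from $U$ to the generic fibre of a Hilbert scheme of $\mathcal S$, which is projective over $\mathcal O_k$. Put $u=u_i+\ell^c\mathsf t$ and $\mathcal R=\mathcal O_v[[\mathsf t]]$. For large $c$ the morphism extends to $\mathrm{Spec}\,\mathcal R$. We obtain a projective flat curve $\mathcal C$ over $\mathcal R$ which maps to $\mathcal S$ and agrees with the pencil over $\mathcal R[1/\ell]$.

Every Azumaya algebra on $\mathcal C$ is split. Indeed it splits on the closed fibre, which is a proper curve over a finite field. The splitting lifts because coherent $\HH^2$ vanishes, and it algebraizes by Grothendieck's existence theorem. Torsion Brauer classes on $\mathcal S$ come from Azumaya algebras by Gabber's theorem (for these facts see \cite[Chapters 4 and 5]{CS}). By the Kummer sequence our class is therefore, on $\mathcal C$, the Chern class of a line bundle.

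Subtracting a multiple of the section of $f$ gives a homomorphism $\Pic(\mathcal C)\to A(\mathcal R[1/\ell])$. Let $\Pi$ be its image. We have shown that $T_\beta\cong[N]^{-1}(P)$ over the disc $|\mathsf t|<1$ for some $P\in\Pi$. So $A_{T_\beta}$ has a section $\mathfrak s$ with $\pi\circ\mathfrak s\in\Pi$.

Let $\mathfrak m$ be the maximal ideal of $\mathcal R$. Consider a line bundle which is trivial modulo $\mathfrak m^{n}$, for large $n$. Over $|\mathsf t|\leq|\ell|$ it is the exponential of a \v Cech cocycle of functions on a fixed formal affine cover, and the norm of this cocycle tends to zero uniformly as $n\to\infty$. So for a fixed large $n$, all these line bundles give sections of $A^+$ over a fixed disc. The group $\Pic(\mathcal C\otimes\mathcal R/\mathfrak m^{n})$ is finitely generated. Hence $\Pi$ is generated by these sections together with finitely many others.

Choose $r\leq e^{-2\kappa}$ so small that $P-Y_{P(u_i)}$ lies in $A^+$ over $|u-u_i|<r$ for all these generators $P$. By Lemma \ref{charts}(3) the same holds for all $P\in\Pi$. Finally choose $y$ with $Ny=\pi\mathfrak s(u_i)$. Then $\pi\circ(\mathfrak s-Y_y)=\pi\circ\mathfrak s-NY_y$ takes values in $A^+$.
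\end{proof}

\section{Proofs of the Main Theorems}
Enlarging $k$ can only lower the degree of a class, so we do this freely. The group $\Br(\Xb)$ vanishes if $\dim X\leq1$. Otherwise choose a smooth complete intersection surface $S\subset X$. By the weak Lefschetz theorem and the Lefschetz $(1,1)$ theorem, the map
$$\HH^2(X(\C),\Z(1))/\NS(\Xb)\to\HH^2(S(\C),\Z(1))/\NS(\Sb)$$
is injective. Let $M_2$ be the order of the torsion in its cokernel, multiplied by the order of the torsion in $\HH^3(X(\C),\Z)$. Then $M_2$ kills the kernel of $\Br(\Xb)\to\Br(\Sb)$.

\subsection{A Fixed Prime}
We use the following consequence of the main theorem of \cite{Qin}. If $\mathcal S$ is regular, proper and flat over $\mathcal O_k$, with geometrically connected generic fibre $S$, then $\Br(\mathcal S)\to\Br(\Sb)^{G_k}$ has finite cokernel.

\begin{theorem}\label{tate}
For every prime $\ell$ the group $\Br(\Xb)^{G_k}[\ell^\infty]$ is finite, and $\NS(X)\otimes\Q_\ell\cong\HH^2(\Xb,\Q_\ell(1))^{G_k}$.
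\end{theorem}

\begin{proof}
The second assertion follows from the first by the Kummer sequence. For the first it suffices to bound the exponent, and we may assume that $X=S$ is a surface. Pulling back by an alteration has kernel of finite exponent on Brauer groups. So by \cite{dJ} we may assume that $S$ has a regular projective flat model $\mathcal S$. By Qin's theorem it is enough to bound the exponent of the image of $\Br(\mathcal S)[\ell^\infty]$.

Let $b\in\Br(\mathcal S)$ be killed by $N=\ell^n$, and lift it to $\tilde\beta\in\HH^2_{\mathrm{fppf}}(\mathcal S,\mu_N)$. The line bundle $\mathcal O(C_u)$ extends to $\mathcal S$. The class
$$\beta=(C_u^2)\,\tilde\beta-\deg(\tilde\beta|_{C_u})\,c_1(\mathcal O(C_u))$$
has degree zero on $C_u$, is Galois invariant and has Brauer class $(C_u^2)b$. By Lemmas \ref{tame} and \ref{wild} it is $R$-admissible for an $R$ independent of $b$. Proposition \ref{box} with $d=1$ shows that $(C_u^2)\,Q!\,M_1$ kills the image of $b$.
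\end{proof}

\begin{remark}\label{drb}
Grant the period orbit theorem, and let $\alpha\in\HH^2(X(\C),\Q(1))$ be a de Rham-Betti class. The algebraicity of its de Rham coordinates is a system of relations among periods. So $\alpha$ is fixed by the connected $2$-adic monodromy group. By Theorem \ref{tate} it lies in $\NS(\Xb)\otimes\Q_2$, and being rational it lies in $\NS(\Xb)\otimes\Q$.
\end{remark}

\subsection{All Primes}
We use two results of \cite{PTL}. In characteristic zero the groups $\HH^2(\Xb,\mu_N)$, with their Galois action and the classes of given divisors, are computable. If the Tate conjecture for divisors holds for $X$ over all finite extensions of $k$, then generators and relations for $\NS(\Xb)$ are computable. By Theorem \ref{tate} the second result applies to $X$ and to $S$. Integral cohomology, pullback maps and cycle classes can be computed by semialgebraic triangulation. Hence $M_2$ and the discriminant of $\NS(\Sb)$ are computable.

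\begin{theorem}\label{largeprimes}
There is a computable $C$ such that every class in $\Br(\Xb)$ of prime order $\ell$ and degree $d$ satisfies $\log\ell\leq Cd$.
\end{theorem}

\begin{proof}
Let $Q$ correspond in Proposition \ref{box} to an integer $R\geq\max_i\int_{\mathrm{fin}}2\kappa(\cdot,u_i)$. Suppose that
$$\ell>\max\big(\ell_0,\ e^d+1,\ Q^d,\ M_1,\ M_2,\ |\mathrm{disc}\,\NS(\Sb)|\big).$$
The given class restricts to a nonzero class $b\in\Br(\Sb)[\ell]$ of degree at most $d$. The orthogonal complement of $\NS(\Sb)/\ell$ in $\HH^2(\Sb,\mu_\ell)$ maps isomorphically onto $\Br(\Sb)[\ell]$. So $b$ has a lift $\beta$ which has degree zero on $C_u$ and at most $d$ conjugates. By Lemmas \ref{tame} and \ref{flat} it is $R$-admissible. Proposition \ref{box} shows that $b$ is killed by an integer prime to $\ell$, which is a contradiction.
\end{proof}

\begin{theorem}\label{algorithm}
The set of classes of degree at most $d$ in $\Br(\Xb)$ is finite, and there is an algorithm which computes it from $X$ and $d$.
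\end{theorem}

\begin{proof}
The primary components of a class of degree at most $d$ have degree at most $d$, and so do their multiples. By Theorem \ref{largeprimes} only the primes $\ell\leq e^{Cd}$ occur. Fix one of them.

The field of definition of an $\ell$-primary class is unramified outside $\ell$ and the primes of bad reduction of $X$. By Hermite's theorem there are finitely many such extensions of degree at most $d$, and they can be listed. Let $k'$ be their compositum. For $n=0,1,2,\dots$ compute
$$B_n=\Br(\Xb)[\ell^n]^{G_{k'}}=\Big(\HH^2(\Xb,\mu_{\ell^n})\big/\big(\NS(\Xb)/\ell^n\big)\Big)^{G_{k'}},$$
and stop as soon as $|B_{n+1}|=|B_n|$. This happens by Theorem \ref{tate}. There is then no invariant class of order $\ell^{n+1}$, hence none of higher order. So $B_n$ contains all $\ell$-primary classes of degree at most $d$. The product of these groups over $\ell\leq e^{Cd}$ is a finite Galois module which we have computed. It remains to list its elements with at most $d$ conjugates.
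\end{proof}

\begin{corollary}\label{BM}
Let $X$ be a smooth projective geometrically connected surface over a number field $k$ such that $\Pic(\Xb)$ is torsion free. Then $X(\mathbb A_k)^{\Br}$ is computable.
\end{corollary}

\begin{proof}
By \cite[Theorem 1]{KT} it suffices to know divisors generating $\Pic(\Xb)$ and a bound for the order of $\Br(X)$ modulo the image of $\Br(k)$. We have $\Pic(\Xb)=\NS(\Xb)$, which is computable. By the Hochschild-Serre spectral sequence, the order in question divides $|\HH^1(k,\Pic(\Xb))|\cdot|\Br(\Xb)^{G_k}|$. The first factor is computable from the Galois module $\Pic(\Xb)$, and the second by Theorem \ref{algorithm}.
\end{proof}

The exponential dependence on $d$ in Theorem \ref{largeprimes} comes mainly from the box principle, which is applied at all complex embeddings at once. This leaves the following question.

\begin{question}
Can one compute from $X$ a constant $C$ such that every class of degree $d$ in $\Br(\Xb)$ has order at most $Cd^{\,C}$?
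\end{question}

\end{document}
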